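\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\from}{\colon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
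\newcommand{\calT}{\mathcal{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\refthm}[1]{Theorem~\ref{Thm:#1}}
\newcommand{\reflem}[1]{Lemma~\ref{Lem:#1}}
\newcommand{\refprop}[1]{Proposition~\ref{Prop:#1}}
\newcommand{\refcor}[1]{Corollary~\ref{Cor:#1}}
\newcommand{\refdef}[1]{Definition~\ref{Def:#1}}
\newcommand{\refsec}[1]{Section~\ref{Sec:#1}}

\title{Cusp shapes of one-cusped hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\geq 4$, the cusp shapes of orientable hyperbolic $n$-manifolds with a single cusp are dense in the Teichm\"uller space of the $(n-1)$-torus. Without orientability, the same holds for every flat manifold that is the mapping torus of a torus automorphism of odd order. In particular, every flat manifold with holonomy of odd prime order is the cross-section of the only cusp of a hyperbolic manifold, and the flat metric can be prescribed to any accuracy.
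\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

The ends of a complete, finite volume hyperbolic $n$-manifold are cusps. We compare two features of these ends: their shape and their number.

A horospherical cross-section of a cusp is a closed flat $(n-1)$-manifold $B$, whose metric is well defined up to scale. Once a marking is chosen, it gives a point in the Teichm\"uller space of $B$, the space of similarity classes of marked flat metrics. This point is the \emph{cusp shape}. Only countably many shapes occur. However, Nimershiem proved that the shapes of torus cusps are dense when $n=3$~\cite{Nimershiem}, and McReynolds proved this in every dimension~\cite{McReynolds}. McReynolds' manifolds are arithmetic, and there is no control on their other cusps.

The number of cusps is harder to prescribe. Farrell and Zdravkovska conjectured that every closed flat manifold is the cusp cross-section of a hyperbolic manifold with exactly one cusp~\cite{FZ}. Long and Reid showed that this fails for orientable manifolds of dimension $4k$, because the $\eta$-invariant of the cross-section must be an integer~\cite{LongReid}. Stover showed that an arithmetic hyperbolic orbifold of dimension at least $30$ never has exactly one cusp~\cite{Stover}.

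In dimension three, Dang and Purcell proved that cusp shapes remain dense among one-cusped manifolds, and even among those of tunnel number one~\cite{DangPurcell}. They remove unwanted cusps by hyperbolic Dehn filling, which has no counterpart in higher dimensions. When $n\geq 4$, does having a single cusp restrict the shape of that cusp? We show that the shapes are still dense.

\begin{theorem}\label{Thm:Tori}
Let $n\geq 4$, and let $U$ be a non-empty open set in the Teichm\"uller space of the $(n-1)$-torus. There is a connected, orientable, complete, finite volume hyperbolic $n$-manifold with exactly one cusp, whose cross-section is a torus with shape in $U$.
\end{theorem}

The method also applies to cusps that are not tori. For $\varphi\in\GL(n-2,\ZZ)$ of finite order, let $B_\varphi$ be the mapping torus of $\varphi$ acting on $\RR^{n-2}/\ZZ^{n-2}$. This is a flat $(n-1)$-manifold.

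\begin{theorem}\label{Thm:OddOrder}
Let $n\geq 4$, let $\varphi\in\GL(n-2,\ZZ)$ have odd order, and let $U$ be a non-empty open set in the Teichm\"uller space of $B_\varphi$. There is a connected, complete, finite volume hyperbolic $n$-manifold with exactly one cusp, whose cross-section is $B_\varphi$ with shape in $U$.
\end{theorem}

Here orientability cannot be required, since the Long--Reid obstruction applies when $n=4$ and $\varphi$ has order three. \refthm{OddOrder} has the following consequence for the unoriented form of the conjecture of Farrell and Zdravkovska.

\begin{named}{\refcor{Prime}}
Every closed flat manifold whose holonomy group has odd prime order is the cusp cross-section of a one-cusped hyperbolic manifold. The shapes realised in this way are dense in its Teichm\"uller space.
\end{named}

The closest earlier results are in dimension four. Kolpakov and Martelli built the first one-cusped hyperbolic $4$-manifolds~\cite{KolpakovMartelli}, and Kolpakov and Slavich built one whose cusp is not a torus~\cite{KolpakovSlavich}. Chen and Rizzi realised a dense set of shapes on each flat $3$-manifold by $4$-manifolds whose isometry group is transitive on the cusps~\cite{ChenRizzi}. These constructions start from Coxeter polytopes, which do not exist in high dimensions. As recorded in~\cite{ChenRizzi}, they leave open even the existence of one-cusped manifolds for $n\geq 5$, so we must build the manifolds along with their shapes.

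We do not settle the conjecture of Farrell and Zdravkovska in general. Our cusps always fibre over the circle with torus fibre, and the construction only yields monodromies that are products of squares.

\begin{question}
Does \refthm{OddOrder} hold for $\varphi$ of even order? Does it hold for flat manifolds that contain no closed totally geodesic hypersurface?
\end{question}

To prove the theorems, we first find a finite cover of an arithmetic manifold in which disjoint totally geodesic hypersurfaces cross every cusp (\refsec{Hyperplanes}). In a further cover these hypersurfaces are all isometric, and the cusps can be widened without changing their number (\refsec{Isometric}). We then cut and reglue along the hypersurfaces, joining the cusps end to end and controlling the length and shear of the result (\refsec{Shapes}). Regluing arithmetic pieces goes back to Gromov and Piatetski-Shapiro~\cite{GPS}, and Kolpakov and Martelli also obtain their single cusp by joining smaller pieces in a cycle. Our finite covers rest on the work of Wise and others recalled in the next section.

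\section{Arithmetic groups and their finite covers}\label{Sec:Covers}

Throughout, $n\geq 4$ and $V=\QQ^{n-2}$. We fix a positive definite integral quadratic form $q$ on $V$, and two isometries $r_1,r_2$ of $(\ZZ^{n-2},q)$ with $r_1^2=1$. These will be specified in \refsec{Shapes}. Let $\rho_j=(r_j,-1)$, acting on $V\oplus\QQ$, and let $R$ be the finite group generated by $\rho_1$ and $\rho_2$.

Model $\HH^n$ on the form $q(y)+t^2-2uv$. Let $G$ be the group of rational isometries of this form that preserve $\HH^n$, and let $\Gamma<G$ be the principal congruence subgroup of level three. Then $\Gamma$ is a torsion-free, orientation-preserving, non-uniform lattice commensurated by $G$. Its parabolic points are the rational points of $\partial\HH^n$. If $\Delta$ is a group acting on a set, we write $\Delta_O$ for the stabiliser of $O$.

By Minkowski's lemma, each cusp group $\Gamma_e$ lies in the group $U_e$ of unipotent elements of $G$ fixing $e$. No element of $\Gamma$ exchanges the two sides of a rational hyperplane, because a primitive vector is not congruent to its negative modulo three.

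Place the parabolic point $e_0$ given by the $u$-axis at infinity in the upper half space. Then $U_{e_0}=V\oplus\QQ$ acts by translations, with Euclidean form $q(y)+t^2$. We regard $\rho_j$ as an element of $G$ fixing $u$ and $v$. Let $H_0$ be the hyperplane $t=0$, and let $S=\Gamma_{H_0}$. The group $S$ is a non-uniform arithmetic lattice in dimension $n-1$.

\subsection{Separability and filling}
In this subsection $\Delta$ is a finite index subgroup of $\Gamma$ or of $S$. It is hyperbolic relative to its cusp groups, and its geometrically finite subgroups are its relatively quasiconvex subgroups~\cite[Corollary~1.6]{Hruska}. Bergeron, Haglund and Wise proved that these subgroups are separable~\cite{BHW}. Since the cusp groups are abelian, a theorem of Minasyan and Mineh~\cite[Theorem~1.8]{MinasyanMineh} gives the following.

\begin{theorem}\label{Thm:Products}
A product of finitely many geometrically finite subgroups of $\Delta$ is closed in the profinite topology. \qed
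\end{theorem}

Thus if a finite union of sets $P_1x_1P_2x_2\cdots P_s$, with each $P_i$ geometrically finite, does not contain the identity, then it misses some finite index normal subgroup.

Given subgroups $\Pi_j$ of a group and normal subgroups $N_j\lhd\Pi_j$, the \emph{filling} along the $N_j$ is the quotient of the group by their normal closure. Below, finite groups count as virtually cyclic, and \emph{special} abbreviates ``word hyperbolic and virtually compact special.''

\begin{theorem}\label{Thm:Filling}
The following hold.
\begin{enumerate}
\item[(a)] The cusp groups of $\Delta$ have finite index subgroups such that every filling along subgroups of these, with virtually cyclic quotients, is special.
\item[(b)] If a group is hyperbolic relative to $\{\Pi_j\}$, there is a finite set of non-trivial elements such that whenever the $N_j$ avoid this set, the groups $\Pi_j/N_j$ embed in the filling, and the filling is hyperbolic relative to them.
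\item[(c)] If a special group is hyperbolic relative to $\{\Pi_j\}$, the $\Pi_j$ have finite index subgroups such that every filling along $N_j$ contained in these, with $\Pi_j/N_j$ virtually cyclic, is special.
\item[(d)] A special group is residually finite, and virtually retracts onto each of its infinite cyclic subgroups. \qed
\end{enumerate}
\end{theorem}

Part (a) is~\cite[Theorem~15.6]{Wise}. It applies because $\Delta$ is virtually sparse special, by~\cite{BHW} and~\cite[Theorem~6.2]{BergeronWise}; see~\cite[Theorem~7.4]{PetrosyanSun}. Part (b) is due to Osin~\cite{Osin}. Part (c) is Wise's malnormal special quotient theorem, in the form given by Agol, Groves and Manning~\cite[Corollary~2.8]{AGM}. Part (d) follows from~\cite{HaglundWise}.

\begin{definition}\label{Def:Peripheral}
A \emph{peripheral collection} in $\Delta$ is a finite malnormal collection $\{\Pi_j\}$ of geometrically finite subgroups, such that every cusp group is conjugate into some $\Pi_j$.
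\end{definition}

Representatives of the cusp groups form one example. The group $\Delta$ is hyperbolic relative to any peripheral collection~\cite[Theorem~1.1]{Yang}.

\begin{lemma}\label{Lem:TwoStep}
Let $\{\Pi_j\}$ be a peripheral collection. There are finite index subgroups $\Delta_e^\circ\leq\Delta_e$, depending equivariantly on $e$, with the following property. Choose $\Lambda_e\leq\Delta_e^\circ$ equivariantly, with $\Delta_e/\Lambda_e$ virtually cyclic. Then there are finite index subgroups $\Pi_j^\circ\lhd\Pi_j$, containing each $\Lambda_e$ that lies in $\Pi_j$, for which the following holds.

If $N_j\lhd\Pi_j$ contains these $\Lambda_e$, lies in $\Pi_j^\circ$, and has virtually cyclic quotient, then $\Delta$ has a special quotient whose kernel meets each $\Pi_j$ in $N_j$. If every $N_j$ has finite index, some finite index normal subgroup of $\Delta$ meets each $\Pi_j$ in $N_j$.
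\end{lemma}

\begin{proof}
Take a finite index normal subgroup of $\Delta$ that avoids the finite set given by (b) for $\{\Pi_j\}$. Let $\Delta_e^\circ$ be its intersection with the subgroup given by (a). The filling $\overline\Delta$ along the $\Lambda_e$ is special. It is also the filling along the normal closures, taken in $\Pi_j$, of the $\Lambda_e$. So by (b), $\overline\Delta$ is hyperbolic relative to the corresponding quotients of the $\Pi_j$. Apply (c) to $\overline\Delta$, shrink the resulting subgroups using (d) so that (b) also applies, and let $\Pi_j^\circ$ be their preimages. The last statement follows from residual finiteness of the special quotient.
\end{proof}

\begin{lemma}\label{Lem:Extension}
Let $\{\Pi_j\}$ be a peripheral collection. Let $\psi_j\from\Pi_j\to V$ be homomorphisms such that the image of each cusp group in $\Pi_j$ spans $V$. Then there are a finite index subgroup $\Delta_1\lhd\Delta$ and a homomorphism $\xi\from\Delta_1\to V$ such that, for all $j$ and all $\gamma\in\Delta$, the map $x\mapsto\xi(\gamma x\gamma^{-1})$ on $\Pi_j\cap\Delta_1$ is $\psi_j$ followed by an element of $\GL(V)$.
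\end{lemma}

\begin{proof}
We work with one coordinate of $V$ at a time, so suppose $\psi_j$ takes values in $\QQ$ and is non-zero on each cusp group. Apply \reflem{TwoStep} with $\Lambda_e=\Delta_e^\circ\cap\ker\psi_j$ and $N_j=\Pi_j^\circ\cap\ker\psi_j$. In the special quotient, each $\Pi_j$ has infinite virtually cyclic image. By (d), some finite index normal subgroup admits, for each conjugate of each of these images, a homomorphism to $\QQ$ that is non-zero on that conjugate. There are finitely many conjugacy classes to consider, so a generic linear combination is non-zero on all of them. On a finite index subgroup of $\Pi_j/N_j$, every homomorphism to $\QQ$ is a multiple of $\psi_j$. Hence the pullback to $\Delta$ restricts to a non-zero multiple of $\psi_j$ on each conjugate.
\end{proof}

\subsection{Decorated hyperplanes}
A \emph{frame} at a parabolic point $e$ is an isomorphism $V\oplus\QQ\to U_e$ given by conjugation by an element of $G$ that carries $e_0$ to $e$. Frames exist by Witt's theorem. Likewise, at each parabolic point $x$ of $H_0$ there is a frame $f_x$ given by an orientation-preserving element of $G$ that preserves $H_0$ and its sides. Since $S_x$ centralises $U_x$, we may choose the $f_x$ to be $S$-equivariant.

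Apply \reflem{Extension} to $S$ and its cusp groups, with the homomorphisms $f_x^{-1}$. We obtain a finite index subgroup $S_*\leq S$ and a homomorphism $\psi\from S_*\to V$ whose restriction to the cusp group at $x$ is $\mu_x\circ f_x^{-1}$, for some $\mu_x\in\GL(V)$. Let $x_1,\dots,x_\nu$ represent the $S_*$-orbits of parabolic points of $H_0$. Write $\pr$ for the projection $V\oplus\QQ\to V$.

\begin{definition}\label{Def:Decorated}
A \emph{decorated hyperplane} is a pair $T=(gS_*,\lambda)$ with $g\in G$ and $\lambda\in\GL(V)$. Its underlying hyperplane is $gH_0$, with positive side the image of $t>0$. At a parabolic point $e=gx$ on it, $T$ determines:
\begin{enumerate}
\item a \emph{label}, the $S_*$-orbit of $x$;
\item a frame $f$, namely $f_x$ followed by conjugation by $g$;
\item a linear map $\theta=\lambda\circ\mu_x\circ\pr\circ f^{-1}\from U_e\to V$.
\end{enumerate}
A set of decorated hyperplanes is \emph{compatible} if, at each parabolic point common to two of them, their maps $\theta$ agree and their frames differ by precomposition with an element of $R$.
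\end{definition}

The group $G$ acts on the left on decorated hyperplanes, and translation by $U_e$ does not change the data at $e$. We often use the same name for $T$ and its underlying hyperplane.

We will need the following examples. For $1\leq i\leq\nu$, let $g_i$ be the inverse of the element giving $f_{x_i}$. Set
\[
T_i=(g_iS_*,\ \mu_{x_i}^{-1}), \qquad T_{\nu+j}=(\rho_jg_1S_*,\ r_j\mu_{x_1}^{-1})\quad (j=1,2).
\]
All of these pass through $e_0$ and have $\theta=\pr$ there. At $e_0$, the hyperplane $T_i$ has label $x_i$ and the identity frame, while $T_{\nu+j}$ has label $x_1$ and frame $\rho_j$.

\section{Disjoint hyperplanes through every cusp}\label{Sec:Hyperplanes}

For each $\Gamma$-orbit of parabolic points, choose a decorated hyperplane through a representative, with $g$ orientation-preserving. Every decorated hyperplane from now on is a $\Gamma$-translate of one of these or of $T_1,\dots,T_{\nu+2}$.

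Let $L$ be a large constant. How large depends only on hyperbolic geometry, and will be clear from Lemmas~\ref{Lem:Quasiconvex} and~\ref{Lem:Forest}. With a parabolic point $e$ at infinity, those of our hyperplanes that do not pass through $e$ are hemispheres of bounded radius. So we may fix a $\Gamma$-invariant system of closed horoballs $B_e$, pairwise more than $L$ apart, such that $B_e$ is more than $L$ from each of our hyperplanes not passing through $e$. The \emph{thick part} is the complement of their interiors. The stabiliser of a hyperplane acts cocompactly on its intersection with the thick part, and has finitely many orbits of parabolic points on it.

\begin{definition}\label{Def:Family}
A \emph{family} is a set of decorated hyperplanes invariant under a finite index subgroup of $\Gamma$. It \emph{covers} the parabolic points lying on its members. A set of decorated hyperplanes is \emph{disjoint} if distinct members do not meet in $\HH^n$. It is \emph{sparse} if every closed ball of radius $L$ centred in the thick part meets at most one member.
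\end{definition}

A sparse set is disjoint, because hyperplanes that meet in $B_e$ pass through $e$, and so also meet on $\partial B_e$. Our goal is a sparse family that covers every parabolic point. We build it by merging orbits one at a time.

\begin{lemma}\label{Lem:Orbit}
If $C$ is a finite, sparse, compatible set, then $\Delta C$ is sparse and compatible for some finite index subgroup $\Delta\lhd\Gamma$.
\end{lemma}

\begin{proof}
Let $T,T'\in C$. The elements $\gamma$ for which $T$ and $\gamma T'$ meet a common ball as in \refdef{Family} form finitely many double cosets $\Gamma_Tx\Gamma_{T'}$. Since $C$ is sparse, such a double coset contains the identity only if $T=T'$ and it equals $\Gamma_T$.

The elements $\gamma$ for which $T$ and $\gamma T'$ share a parabolic point form finitely many sets $\Gamma_Tx\Gamma_e\Gamma_{T'}$, with $e$ on $T'$ and $xe$ on $T$. If such a set contains the identity, it can be rewritten as $\Gamma_T\Gamma_e\Gamma_{T'}$ with $e$ on both $T$ and $T'$.

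By \refthm{Products}, choose $\Delta$ to miss all the above sets that do not contain the identity. Then $\Delta C$ is sparse. Suppose distinct members $T$ and $\gamma T'$ share a parabolic point, with $\gamma\in\Delta$. Then $\gamma=sws'$ with $s\in\Gamma_T$, $w\in\Gamma_e$, $s'\in\Gamma_{T'}$, and $e$ on both $T$ and $T'$. The pair $(T,\gamma T')$ is the image under $s$ of $(T,wT')$, which is compatible at $e$. Disjoint hyperplanes share at most one ideal point, so $\Delta C$ is compatible.
\end{proof}

\subsection{Inserting a hyperplane}
Write $T^+$ for the closed $1$-neighbourhood of $T$, and say that $A$ is \emph{near} $T$ if $A$ meets $T^+$. Hyperplanes with a common ideal point are near each other. For sparse families $\calA$ and $\calT$, let $X(\calA,\calT)$ be the union of the hyperplanes $A\in\calA$, the sets $T^+$ for $T\in\calT$, and the horoballs $B_e$ for $e$ covered by $\calT$. The next lemma is a combination theorem in the spirit of Baker and Cooper~\cite{BakerCooper}.

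\begin{lemma}\label{Lem:Quasiconvex}
There is a universal constant $\kappa$ such that the following holds if $L$ is large. Let $X_0$ be a component of $X(\calA,\calT)$. Any $x,y\in X_0$ are joined in $X_0$ by a path of length at most $\kappa\, d(x,y)+\kappa$, and the geodesic between them lies within $\kappa$ of $X_0$. If $\Delta\leq\Gamma$ has finite index and preserves both families, then $\Delta_{X_0}$ is geometrically finite.
\end{lemma}

\begin{proof}
We start with an estimate. Let $Y$ and $Z$ be closed convex sets such that $Y$ meets the $1$-neighbourhood $Z^+$. Let $x\in Y$ and $y\in Z^+$ be at distance $d$. Join $x$ to a point of $Y\cap Z^+$ by a geodesic of length $l$. At time $\tau$ along it, the hyperbolic sine of the distance to $Z$ is at most $\sinh(d+1)\exp(-\tau)+\sinh(1)\exp(\tau-l)$. If $l>d+4$, this is less than $\sinh(1)$ at $\tau=d+2$. So in any case $Y\cap Z^+$ has a point within $d+4$ of $x$. Hence $x$ and $y$ are joined in $Y\cup Z^+$ by a path of length at most $3d+8$.

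Now let $\alpha$ be a path in $X_0$ of length at most $L-1$. If $\alpha$ misses the horoballs, then by sparseness it lies in a single $A$, a single $T^+$, or a union $A\cup T^+$ of two sets that meet. Suppose instead that $\alpha$ meets $B_e$. Then it meets no other horoball, and every hyperplane involved passes through $e$. If $\calT$ does not cover $e$, then $\alpha$ lies in a single member of $\calA$. If $\calT$ covers $e$, then either $\alpha\subset B_e$, or $\alpha$ meets the thick part and lies in the union of $B_e$, at most one $A$, and at most one $T^+$. These sets meet pairwise. A horoball is the $1$-neighbourhood of a smaller horoball, so in every case the estimate applies to the endpoints of $\alpha$.

Thus a shortest path in $X_0$ is a $(3,8)$-quasigeodesic on every subpath of length at most $L-1$. For large $L$, the local-to-global principle and stability of quasigeodesics give $\kappa$.

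The convex hull of the limit set of $\Delta_{X_0}$ lies in a bounded neighbourhood of $X_0$. Modulo $\Delta_{X_0}$, the set $X_0$ involves finitely many hyperplanes and horoballs, and their stabilisers in $\Delta$ preserve $X_0$. So every bounded neighbourhood of $X_0$ has finite volume quotient, and $\Delta_{X_0}$ is geometrically finite~\cite{Bowditch}.
\end{proof}

\begin{definition}\label{Def:Safe}
A family $\calS$ is \emph{safe} for $\calA$ if each parabolic point covered by $\calA$ is either covered by $\calS$, or lies on a member of $\calA$ that is near no member of $\calS$. In this case, let $\calA*\calS$ consist of $\calS$ and the members of $\calA$ that are near no member of $\calS$.
\end{definition}

The family $\calA*\calS$ covers every point covered by $\calA$ or $\calS$. If $\calA$ and $\calS$ are each disjoint and compatible, then so is $\calA*\calS$, since its two parts have no ideal point in common.

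\begin{lemma}\label{Lem:Safe}
Let $\calA$ and $\calT$ be sparse families, and let $X_0$ be a component of $X(\calA,\calT)$. Then $\calT$ has a subfamily that is safe for $\calA$ and contains all members of $\calT$ in $X_0$.
\end{lemma}

\begin{proof}
Let $\Delta$ preserve both families, let $J=\Delta_{X_0}$, and let $\calA_0$ and $\calT_0$ be the sets of members lying in $X_0$. The parabolic points on members of $\calA_0$ but on no member of $\calT_0$ fall into finitely many $J$-orbits. Choose representatives $e_i$.

No member of $\calT$ passes through $e_i$, since it would be near a member of $\calA_0$ and hence lie in $\calT_0$. So inside $B_{e_i}$, the set $X(\calA,\calT)$ is a union of disjoint vertical hyperplanes. Any two of these contain points at distance at most $1$, arbitrarily deep in the horoball. By \reflem{Quasiconvex}, they cannot both lie in $X_0$. Infinitely many members of $\calA$ pass through $e_i$, so we may pick one, $A_i$, that is not in $\calA_0$.

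The set $\calA_0$ consists of finitely many orbits $JA$, and the double cosets $J\Delta_A$ are closed by \refthm{Products}. Hence there is a finite index subgroup $\Delta'\lhd\Delta$ such that no $A_i$ lies in $\Delta'\calA_0$. Put $\calS=\Delta'\calT_0$. Both $\calS$ and $\Delta'\calA_0$ are invariant under $\Delta'J$, and every member of $\calA$ near a member of $\calS$ lies in $\Delta'\calA_0$.

Let $e$ be covered by $\calA$ but not by $\calS$. If no member of $\Delta'\calA_0$ passes through $e$, there is nothing to prove. Otherwise $e=\gamma e_i$ for some $i$ and some $\gamma\in\Delta'J$. Then $\gamma A_i$ passes through $e$ and is near no member of $\calS$.
\end{proof}

\subsection{Heights}
\reflem{Safe} inserts one hyperplane, but may cover only a small part of what $\calT$ covers. To insert many hyperplanes without interference, we separate them by a height function. The use of two distant walls below is related to the wall projection arguments of Haglund and Wise; see~\cite{Shepherd}.

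\begin{lemma}\label{Lem:Heights}
Let $\calA$ be a family, possibly empty, and let $\calT$ be a disjoint family. Let $E$ be the set of parabolic points covered by $\calT$ but not by $\calA$. There are a finite index subgroup $\Delta\leq\Gamma$ preserving both families, and a homomorphism $\omega\from\Delta\to\ZZ$, such that $\omega$ vanishes on the stabiliser of every member of $\calA\cup\calT$, and $\omega(\Delta_e)\neq 0$ if and only if $e\in E$.
\end{lemma}

\begin{proof}
Start with any $\Delta$ preserving both families. Fix $e\in E$ and a member $T\in\calT$ through $e$. By an \emph{object} we mean a member of $\calA$ or a parabolic point not in $E$. An object is \emph{incident} to a hyperplane if it meets it or lies on it. With $e$ at infinity, the members of $\calA$ are hemispheres of bounded radius. So there is $w\in\Delta_e$ such that $T'=wT$ differs from $T$, and no object is incident to both.

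The objects incident to $T$ form finitely many $\Delta_T$-orbits, and similarly for $T'$. Hence the elements of $\Delta$ that carry an object incident to $T$ to an object incident to $T'$ form finitely many sets $\Delta_{T'}x\Delta_O\Delta_T$. None contains the identity. Also, the members of $\Delta T$ through $e$ form finitely many $\Delta_e$-orbits. By \refthm{Products}, there is a finite index subgroup $\Delta'\lhd\Delta$ such that:
\begin{enumerate}
\item $\Delta'T\neq\Delta'T'$;
\item no object is incident both to a member of $\Delta'T$ and to a member of $\Delta'T'$;
\item every member of $\Delta'T$ through $e$ lies in $\Delta_eT$.
\end{enumerate}

Give the members of $\Delta'T$ the letter $a$, and those of $\Delta'T'$ the letter $b$. These hyperplanes are disjoint. Reading the letters crossed between a base point and its image defines a homomorphism from $\Delta'$ to the infinite dihedral group $\langle a,b\mid a^2,b^2\rangle$. A subgroup preserving a connected set that meets only one kind of letter has finite image. By (2), this applies to the stabiliser of each object, using the horoball in the case of a parabolic point. It also applies to the stabiliser of each member of $\calT$.

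By (3), the $a$-hyperplanes through $e$ form one orbit of the group $\Delta_e\cap\Delta'\Delta_T$, so they are equally spaced. The $b$-hyperplanes through $e$ are their translates by $w$. Thus the letters alternate along $\partial B_e$, and $\Delta'_e$ has infinite image.

Restricting to the preimage of $\langle ab\rangle$ gives a homomorphism to $\ZZ$ that is non-zero on the stabiliser of $e$, and vanishes where required. Do this for a representative $e$ of each $\Delta$-orbit in $E$. Pass to a finite index normal subgroup on which all $\Delta$-conjugates of these homomorphisms are defined. This subgroup has finitely many orbits in $E$, so a generic integer combination of the conjugates is the required $\omega$.
\end{proof}

Given $\omega$, we may assign an integer \emph{height} $h(O)$ to each member of $\calA\cup\calT$ and each parabolic point not in $E$, so that $h(\gamma O)=h(O)+\omega(\gamma)$ for $\gamma\in\Delta$.

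\begin{lemma}\label{Lem:Thin}
A disjoint family $\calT$ has a sparse subfamily which contains, for each $T\in\calT$ and each parabolic point $e$ on $T$, a $\Gamma_e$-translate of $T$.
\end{l,emma}

\begin{proof}
Apply \reflem{Heights} with $\calA$ empty. By \reflem{Orbit}, we may shrink $\Delta$ so that each of the $\Delta$-orbits $\calT_1,\dots,\calT_s$ in $\calT$ is sparse. There are finitely many orbits of pairs of members meeting a common ball as in \refdef{Family}. Let $D$ bound the difference in height for such pairs.

For a large prime $p$, keep those $T\in\calT_i$ with $h(T)\equiv(D+1)i \pmod p$. Two kept members meeting a common ball lie in the same $\calT_i$, and so are equal. If $e$ is covered by $\calT$, then $\omega(\Delta_e)$ is one of finitely many non-zero subgroups of $\ZZ$, so it maps onto $\ZZ/p$. Hence each member through $e$ has a $\Delta_e$-translate that is kept.
\end{proof}

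\begin{lemma}\label{Lem:Merge}
If $\calA$ and $\calT$ are sparse families, then $\calT$ has a subfamily that is safe for $\calA$ and covers every point covered by $\calT$ but not by $\calA$.
\end{lemma}

\begin{proof}
Take $E$, $\Delta$, $\omega$ from \reflem{Heights}, and choose heights. There are finitely many orbits of pairs consisting of a parabolic point not in $E$ and a member of $\calA\cup\calT$ through it. If $A\in\calA$ is near $T\in\calT$, then either $A$ meets $T^+$ in the thick part, which happens for finitely many orbits of pairs, or both pass through a parabolic point not in $E$. So a single constant $D$ bounds the difference in height for pairs of both kinds. Fix an integer $m>4D$.

For $T\in\calT$, apply \reflem{Safe} to $\calA$ and the orbit of $T$ under $\omega^{-1}(m\ZZ)$. This gives a safe family containing $T$, on which the height is constant modulo $m$. Do this for a representative of each $\Delta$-orbit, and take all $\Delta$-translates. We obtain finitely many safe families $\calS_1,\dots,\calS_s$ with union $\calT$, such that the heights on $\calS_i$ are congruent modulo $m$ to some $h_i\in[0,m)$. Let $\Delta'\leq\omega^{-1}(m\ZZ)$ be a finite index subgroup preserving each of them. For a large prime $p$, set
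\[
\calS=\bigcup_i\,\{T\in\calS_i \mid h(T)\equiv h_i+2im \pmod{pm}\}.
\]
Distinct heights occurring in $\calS$ differ by more than $m$, and each such height arises from just one index $i$.

Suppose $e\in E$ lies on $T\in\calS_i$. The group $\omega(\Delta'_e)$ is one of finitely many non-zero subgroups of $m\ZZ$, so it maps onto $m\ZZ/pm\ZZ$. Thus some $\Delta'_e$-translate of $T$ is in $\calS$, and $\calS$ covers $e$.

Now suppose $e$ is covered by $\calA$ but not by $\calS$. Let $I=[h(e)-2D,\,h(e)+2D]$. Any member of $\calT$ that passes through $e$, or is near a member of $\calA$ through $e$, has height in $I$. If no member of $\calS$ has height in $I$, we are done. Otherwise, since $m>4D$, there is an index $i$ such that $\calS$ and $\calS_i$ have exactly the same members with height in $I$. Then $\calS_i$ does not cover $e$. As $\calS_i$ is safe, some member of $\calA$ through $e$ is near no member of $\calS_i$, and hence near no member of $\calS$.
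\end{proof}

\begin{proposition}\label{Prop:Family}
There is a sparse, compatible family $\calF$ that covers every parabolic point and contains a $\Gamma_{e_0}$-translate of each of $T_1,\dots,T_{\nu+2}$.
\end{proposition}

\begin{proof}
Apply \reflem{Orbit} to each hyperplane chosen at the start of this section, and take $\Gamma$-translates of the resulting orbits. This gives finitely many sparse, compatible families that together cover every parabolic point. Combine them one at a time, using \reflem{Merge} and the operation $*$, and restore sparseness after each step by \reflem{Thin}. The result is a sparse, compatible family $\calA$ covering every parabolic point.

Translate $T_1,\dots,T_{\nu+2}$ by elements of $\Gamma_{e_0}$ so that they are far apart along $\partial B_{e_0}$. They then form a sparse, compatible set $C$, which lies in a sparse, compatible family $\calT$ by \reflem{Orbit}. All members of $C$ meet $B_{e_0}$, so they lie in one component of $X(\calA,\calT)$. By \reflem{Safe}, some subfamily $\calS\subset\calT$ contains $C$ and is safe for $\calA$. Apply \reflem{Thin} to $\calA*\calS$.
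\end{proof}

\section{Isometric hypersurfaces}\label{Sec:Isometric}

Let $\Delta\leq\Gamma$ be a finite index subgroup preserving $\calF$. The \emph{incidence graph} of $\calF$ has a vertex for each member and each parabolic point, and an edge whenever the point lies on the member. By sparseness, its components correspond to those of $X(\emptyset,\calF)$.

\begin{lemma}\label{Lem:Forest}
Each component of the incidence graph is a tree. The stabilisers of the components, one from each $\Delta$-orbit, form a peripheral collection in $\Delta$.
\end{lemma}

\begin{proof}
Suppose there is an embedded cycle. In each hyperplane of the cycle, take the common perpendicular of the two adjacent horoballs. In each horoball, join the two resulting endpoints by a geodesic. This gives a closed polygon with all angles at least $\pi/2$. Its sides are longer than $L$, by the choice of horoballs and by sparseness. For large $L$ there is no such polygon.

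The stabilisers are geometrically finite by \reflem{Quasiconvex}, and each cusp group lies in one of them. Points in distinct components of $X(\emptyset,\calF)$ are more than $L-1$ apart. If a non-trivial element preserved two components, it would fix an ideal point in the closure of both. Rays to this point from the two components are asymptotic, and stay within $\kappa$ of their respective components. This is impossible once $L>2\kappa+2$. So the collection is malnormal.
\end{proof}

Let $M=\HH^n/\Delta_2$, where $\Delta_2\leq\Delta$ has finite index. The members of $\calF$ project to disjoint, embedded, co-oriented, totally geodesic hypersurfaces, which we call the \emph{walls} of $M$. A \emph{crossing} is a cusp of a wall. It lies in a cusp of $M$, and has a label and a frame.

Suppose that, for some normal subgroup $K\lhd S_*$, every member $(gS_*,\lambda)$ of $\calF$ has stabiliser $gKg^{-1}$ in $\Delta_2$. Then we say the walls are \emph{modelled on $K$}. In this case the elements $g'sg^{-1}$, for $s\in S_*$, induce isometries between any two walls, which we call \emph{marked isometries}. They preserve labels and frames. Any crossing is taken to any other crossing with the same label by some marked isometry.

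\begin{proposition}\label{Prop:Walls}
There are a finite index subgroup $\Delta_2\lhd\Delta$, an integer $N>0$, and a homomorphism $\xi\from\Delta_2\to\ZZ^{n-2}$ such that $M=\HH^n/\Delta_2$ has the following properties.
\begin{enumerate}
\item The walls are modelled on a finite index subgroup $K\lhd S_*$.
\item In the frame of any of its crossings, each cusp has lattice $N\ZZ^{n-1}$.
\item Each cusp is crossed by at least two walls, and at most once by each. Two cusps are crossed by at most one common wall.
\item On the group of each wall, $\xi$ is $\psi$ followed by an element of $\GL(V)$. On each cusp lattice, it is $\pr$ followed by an element of $\GL(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi$ be the stabiliser of a component of the incidence graph. By \reflem{Forest}, $\Pi$ is the fundamental group of a finite graph of groups, with vertex groups $\Delta_T$ and $\Delta_e$. For $T=(gS_*,\lambda)$, consider the homomorphism $x\mapsto\lambda\psi(g^{-1}xg)$ on $\Delta_T\leq gS_*g^{-1}$. On $\Delta_e$ consider $\theta$, which is well defined by compatibility. These homomorphisms are equivariant and agree on edge groups, so they extend to a homomorphism $\Pi\to V$. \reflem{Extension} gives $\Delta_1\lhd\Delta$ and $\xi$, which we scale to be integral. Property (4) will follow once $\Delta_2\leq\Delta_1$.

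For each parabolic point $e$, let $f$ be the frame of a member of $\calF$ through $e$, and put $\Lambda_e=f(N\ZZ^{n-1})$. This does not depend on the member, since $R$ preserves $\ZZ^{n-1}$. Take $N$ so divisible that $\Lambda_e\leq\Delta_e^\circ\cap\Delta_1$, in the notation of \reflem{TwoStep}, and that $\frac12\Lambda_e\leq\Delta_e$. By the same lemma, applied to $S_*$ and its cusp groups, we may also assume there is a finite index subgroup $K_1\lhd S_*$ whose cusp group at each $x$ is $f_x(N\ZZ^{n-2})$.

Let $\Pi^\circ\lhd\Pi$ be the subgroup that \reflem{TwoStep} gives for the lattices $\Lambda_e$, intersected with $\Delta_1$. For each member $(gS_*,\lambda)$ in the component of $\Pi$, the group $S_*\cap g^{-1}\Pi^\circ g$ has finite index in $S_*$ and contains every $f_x(N\ZZ^{n-2})$. Over all components, only finitely many such groups arise up to conjugacy in $S_*$. Let $K$ be the intersection of $K_1$ with all their conjugates. Then $K$ is normal of finite index in $S_*$, it has the same cusp groups as $K_1$, and $gKg^{-1}\leq\Pi^\circ$.

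The subgroups $gKg^{-1}\lhd\Delta_T$ and $\Lambda_e\lhd\Delta_e$ meet the edge group $\Delta_T\cap\Delta_e$ in the same subgroup. Hence the quotient of $\Pi$ by all of them is the fundamental group of a finite graph of finite groups, with vertex groups $\Delta_T/gKg^{-1}$ and $\Delta_e/\Lambda_e$. This quotient is residually finite. So it has a finite index normal subgroup, inside the image of $\Pi^\circ$, whose non-trivial elements move every vertex of the Bass--Serre tree a distance greater than four. Let $\Pi'\lhd\Pi$ be the preimage of this subgroup.

By \reflem{TwoStep}, there is a finite index subgroup $\Delta_2\lhd\Delta$ meeting each $\Pi$ in $\Pi'$. We may intersect it with $\Delta_1$. Then (1), (2) and (4) hold. The quotient of the incidence graph by $\Delta_2$ has no cycle of length two or four. Each cusp has at least two crossings because $\frac12\Lambda_e\leq\Delta_e$. This gives (3).
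\end{proof}

We use $\xi$ to widen the cusps in the directions parallel to the walls. By (4), the image under $\xi$ of the sublattice $N\ZZ^{n-2}$ of each cusp has finite index in $\ZZ^{n-2}$. Let $D$ be the product of these indices.

\begin{lemma}\label{Lem:Widen}
For $m$ coprime to $D$, let $M_m\to M$ be the cover defined by $\xi$ modulo $m$. Each wall, cusp and crossing of $M$ has connected preimage. The walls of $M_m$ are modelled on a subgroup $K_m\lhd S_*$, and each cusp has lattice $mN\ZZ^{n-2}\oplus N\ZZ$. The deck group consists of marked isometries on each wall, and acts on each cusp as the group of translations $N\ZZ^{n-2}/mN\ZZ^{n-2}$.
\end{lemma}

\begin{proof}
On the group $N\ZZ^{n-2}$ of each crossing, $\xi$ induces an isomorphism from $N\ZZ^{n-2}/mN\ZZ^{n-2}$ to $(\ZZ/m)^{n-2}$. It vanishes on the last factor of each cusp lattice. This gives the statements about connected preimages and about cusps.

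The image under $\xi$ of a wall group has index coprime to $m$ in $\ZZ^{n-2}$. So by (4), the cover of each wall corresponds to
\[ K_m=\{x\in K\mid \psi(x)\in m\,\psi(K)\}. \]
This does not depend on the wall. It is normal in $S_*$, because $K$ is normal and $\psi$ is invariant under conjugation. The deck group acts on each wall as $K/K_m$.
\end{proof}

\section{Cusp shapes of one-cusped manifolds}\label{Sec:Shapes}

We now join the cusps into one. Let $k$ be the number of cusps of $M$, and hence of $M_m$. Let $c_0$ be the cusp of $e_0$, with the identity frame. Give each other cusp the frame of one of its crossings. Up to a common scale, these frames identify the cusp cross-sections of $M_m$ with the flat manifold $\TT\times(\RR/N\ZZ)$, where $\TT=(\RR^{n-2},q)/mN\ZZ^{n-2}$. We call the second factor the \emph{circle} of the cusp. A crossing is a fibre $\TT\times\{z\}$. It is \emph{positive} or \emph{negative} according to whether its co-orientation agrees with the direction of the circle.

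Assign an integer weight to each wall. For a prime $p$, the weighted intersection number with the walls, taken modulo $p$, defines a cyclic cover $M_{m,p}\to M_m$. Each wall lifts isometrically to $p$ walls.

\begin{lemma}\label{Lem:Placement}
Let $\epsilon>0$. There are weights such that the following holds for all large primes $p$ and all $m$ coprime to $D$. Each cusp of $M_m$ has connected preimage in $M_{m,p}$, with cross-section $\TT\times(\RR/pN\ZZ)$. Given a wall $\Sigma$ of $M_m$, and a point on the lifted circle of each cusp that $\Sigma$ crosses, some lift of $\Sigma$ crosses these circles within $\epsilon pN$ of the given points.
\end{lemma}

\begin{proof}
Let $n_c$ be the weighted intersection number of the circle of $c$ with the walls. This is a linear form in the weights, independent of $m$. By \refprop{Walls}(3), these forms are non-zero and pairwise non-proportional. So the rational functions $1/n_c$ are linearly independent.

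There is a constant $b$ such that a closed subgroup of $(\RR/\ZZ)^k$ is $\epsilon$-dense unless it is killed by a non-zero character with coefficients bounded by $b$. Choose the weights so that every $n_c$ is non-zero, and $\sum_c a_c/n_c\neq0$ for each non-zero integer vector $(a_c)$ with $|a_c|\leq b$. For large $p$, the same is true modulo $p$.

Then each cusp has connected preimage. A generator of the deck group rotates the lifted circle of $c$ through the fraction $n_c^{-1}/p$ of a turn, where the inverse is taken modulo $p$. By the choice of $b$, the vector of these fractions generates an $\epsilon$-dense subgroup of $(\RR/\ZZ)^k$. Since $\Sigma$ crosses each cusp at most once, the lemma follows.
\end{proof}

\subsection{Swaps}
Let $a\from\Sigma\to\Sigma'$ be a marked isometry between distinct walls of $M_{m,p}$. To \emph{swap} along $a$, cut along both walls, and use $a$ to glue each side of $\Sigma$ to the opposite side of $\Sigma'$. Since $a$ preserves frames, it matches the horospherical cross-sections. So swapping along finitely many disjoint pairs of walls gives a complete, finite volume hyperbolic manifold. If $\det r_1=\det r_2=-1$, then $\rho_1$ and $\rho_2$ preserve orientation, as does every $g$ in a decoration, and the new manifold is orientable.

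We record the effect on the cusps as follows. For each crossing of $\Sigma$, draw a \emph{chord} from its point on a circle to the point of its image under $a$. The chord carries an isometry $g$ of $\TT$, the restriction of $a$. It is \emph{plain} if the two crossings have the same sign, and \emph{twisted} otherwise. To trace a new cusp, travel along a circle. On reaching an end of a chord, jump to the other end, applying $g$ in the direction of the chord or $g^{-1}$ against it. Keep the direction of travel if the chord is plain, and reverse it if the chord is twisted.

We use three patterns of chords, of the kind used to find one-face embeddings of graphs~\cite{Xuong}. In each pattern, the short arcs mentioned contain no ends of other chords.

\smallskip
\emph{Neutral pair.} Take two chords with the same map $g$, both plain or both twisted. Place their initial points at the ends $z_1<z_2$ of a short arc, and their terminal points at the ends of another short arc, with $z_1'<z_2'$ if they are plain and $z_2'<z_1'$ if they are twisted. A traveller arriving at one short arc runs through the other instead, and then resumes the original route. The maps applied are $g$ and $g^{-1}$, which cancel.

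\smallskip
\emph{Reversal.} Take one twisted chord from $z$ to $z'$, where $[z,z']$ is a short arc. A traveller arriving at $z$ jumps to $z'$, runs backwards to $z$, jumps to $z'$ again, and continues forwards. The total map is $g^2$.

\smallskip
\emph{Splice.} Take points $y_1<z_1<y_2<z_2$ in a short arc of the circle of $c_0$, and points $w_1,w_2$ on the circle of another cusp $c$. Draw plain chords from $y_1$ to $w_1$ and from $y_2$ to $w_2$, both with map $g$. Draw a twisted chord from $z_1$ to $z_2$, with map $g'$. A traveller arriving at $y_1$ runs through the following arcs in order:
\begin{enumerate}
\item forwards along $c$ from $w_1$ to $w_2$;
\item forwards from $y_2$ to $z_2$;
\item backwards from $z_1$ to $y_1$;
\item backwards along $c$ from $w_1$ to $w_2$;
\item backwards from $y_2$ to $z_1$.
\end{enumerate}
The traveller then leaves forwards from $z_2$, having covered the short arc and the whole circle of $c$. The maps applied are $g,\,g^{-1},\,g'^{-1},\,g,\,g^{-1},\,g'$, which cancel.

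\smallskip
For an isometry $\varphi$ of $(\ZZ^{n-2},q)$, a vector $s\in\RR^{n-2}$, and $\ell>0$, let $B(q,\varphi,s,\ell)$ be the flat manifold obtained from $\big((\RR^{n-2},q)/\ZZ^{n-2}\big)\times[0,\ell]$ by gluing $(y,\ell)$ to $(\varphi y+s,0)$.

\begin{proposition}\label{Prop:OneCusp}
Suppose that
\begin{equation}\label{Eqn:Shear}
4\ZZ^{n-2}\subset 2(1+r_1)\ZZ^{n-2}+(1+r_2+r_2^2+r_2^3)\ZZ^{n-2}.
\end{equation}
For any $s\in\RR^{n-2}$ and $\ell>0$, there are connected, complete, finite volume hyperbolic $n$-manifolds with exactly one cusp, whose cross-sections are similar to $B(q,r_2^4,s',\ell')$ with $(s',\ell')$ arbitrarily close to $(s,\ell)$. They are orientable if $\det r_1=\det r_2=-1$.
\end{proposition}

\begin{proof}
By \refprop{Family}, the cusp $c_0$ has a crossing with the identity frame for every label. It also has crossings with label $x_1$ and frames $\rho_1$ and $\rho_2$. So we may choose the following marked isometries between walls of $M$, each with one \emph{distinguished} crossing.
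\begin{enumerate}
\item[(i)] For each cusp $c\neq c_0$, an isometry $\sigma_c$ taking a crossing of $c_0$ with the identity frame to the crossing that defines the frame of $c$. Its distinguished chord is plain.
\item[(ii)] For $j=1,2$, an isometry $\tau_j$ taking a crossing of $c_0$ with the identity frame to a crossing of $c_0$ with frame $\rho_j$. Its distinguished chord is twisted, and the map on it has linear part $r_j$.
\end{enumerate}
Lift these to marked isometries between walls of $M_m$, keeping the same names. Let $\tau_j'$ be $\tau_j$ followed by a deck transformation of $M_m\to M$, to be chosen later.

A \emph{copy} of one of these isometries is the induced map between a lift of its domain and a lift of its range in $M_{m,p}$. Corresponding chords of two copies carry the same map of $\TT$. We will swap along copies that come in pairs. In each pair, all corresponding chords other than the distinguished ones are placed as neutral pairs. The distinguished chords are placed in the following order along the circle of $c_0$.

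First, for each $c\neq c_0$, take a pair of copies of $\sigma_c$ and a pair of copies of $\tau_1$. Three of their four distinguished chords form a splice of $c$ into $c_0$, and the fourth forms a reversal just after it. Next, take a pair of copies of $\tau_2'$, whose distinguished chords form two reversals. Finally, do the same with $\tau_1'$. Put all the patterns in disjoint places.

This prescribes finitely many distinct points on the circles, and only their cyclic order matters. The prescription does not depend on $m$ or on the deck transformations, since these preserve each crossing. By \reflem{Placement}, for all large $p$ and all $m$ coprime to $D$, it is realised by distinct walls of $M_{m,p}$. Let $M'$ be the result of the swaps.

A traveller going once around $c_0$ now covers every arc of every circle exactly once. Thus $M'$ has exactly one cusp, and its cross-section is a bundle with fibre $\TT$ over a circle of length $kpN$. Each piece of the cut manifold has a cusp, because its boundary does. So $M'$ is connected.

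Only reversals contribute to the monodromy of this bundle. Those that follow the splices contribute translations, because $r_1^2=1$. Let $g_j(y)=r_jy+\beta_j$ be the map on the distinguished chord of $\tau_j'$. The monodromy is a translation followed by $g_2^4$ and then by $g_1^4$. So it has the form
\[
y\longmapsto r_2^4\,y+2(1+r_1)\beta_1+(1+r_2+r_2^2+r_2^3)\beta_2+\beta,
\]
where $\beta$ does not depend on the deck transformations. By \reflem{Widen}, these transformations let us add arbitrary elements of $N\ZZ^{n-2}$ to $\beta_1$ and $\beta_2$. By \eqref{Eqn:Shear}, we can therefore change the translation part of the monodromy by any element of $4N\ZZ^{n-2}$.

Rescale by $1/mN$. The cross-section becomes $B(q,r_2^4,s',kp/m)$, where $s'$ may be any point in a certain coset of $\frac4m\ZZ^{n-2}$. Now let $p\to\infty$, and take $m\equiv1\pmod D$ as close as possible to $kp/\ell$. Then $kp/m\to\ell$, and $s'$ can be chosen to tend to $s$.
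\end{proof}

\subsection{Proofs of the theorems}
To keep the manifold orientable, we need $q$ to admit reflections. The next lemma shows that this costs nothing for tori. The matrix argument is of the type used by Paz and Schnorr~\cite{PazSchnorr}.

\begin{lemma}\label{Lem:Cubic}
Let $q_0$ be the sum of $n-2$ squares. With all possible markings, the tori $B(q_0,1,s,\ell)$ are dense in the Teichm\"uller space of the $(n-1)$-torus.
\end{lemma}

\begin{proof}
Fix an inner product on $\ZZ^{n-1}\otimes\RR$. Choose an integer $(n-1)\times(n-2)$ matrix $W$ whose columns, after a common scaling, are nearly orthonormal. Write $W=PW_0P'$ in Smith normal form, with $P,P'$ unimodular and $W_0$ diagonal. Let $W_1$ have ones just below the diagonal and zeros elsewhere.

For an integer $t$, deleting the first row of $tW_0+W_1$ leaves a triangular matrix with determinant one. Hence the columns of $P(tW_0+W_1)P'$ extend to a basis of $\ZZ^{n-1}$. For large $t$ they are also nearly orthonormal after scaling. A small change of inner product makes them exactly orthogonal and of equal length. The resulting torus is similar to some $B(q_0,1,s,\ell)$.
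\end{proof}

\begin{proof}[Proof of \refthm{Tori}]
Take $q=q_0$. Since $n-2\geq2$, we may let $r_1$ and $r_2$ change the signs of the first and second coordinates respectively. Both have determinant $-1$, and $r_2^4=1$. The right side of \eqref{Eqn:Shear} equals $4\ZZ^{n-2}$. By \reflem{Cubic}, the set $U$ contains a torus $B(q_0,1,s,\ell)$ with some marking, and hence contains all those with nearby parameters. Apply \refprop{OneCusp}.
\end{proof}

\begin{proof}[Proof of \refthm{OddOrder}]
A flat metric on $B_\varphi$ gives a discrete cocompact action of $\ZZ^{n-2}\rtimes_\varphi\ZZ$ on Euclidean space. The normal abelian subgroup $\ZZ^{n-2}$ acts by translations, which span a hyperplane. The generator of $\ZZ$ has linear part $\varphi$ on this hyperplane, and by cocompactness it translates the normal direction. So the metric has the form $B(q,\varphi,s,\ell)$, for a real $\varphi$-invariant form $q$. By averaging, rational $\varphi$-invariant forms are dense among these. Thus after scaling, $U$ contains such a metric with $q$ integral.

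Take $r_1=1$. Since $\varphi$ has odd order, it has a power $r_2$ with $r_2^4=\varphi$. Then \eqref{Eqn:Shear} holds, and \refprop{OneCusp} applies.
\end{proof}

\begin{corollary}\label{Cor:Prime}
Every closed flat manifold whose holonomy group has odd prime order is the cusp cross-section of a one-cusped hyperbolic manifold. The shapes realised in this way are dense in its Teichm\"uller space.
\end{corollary}

\begin{proof}
Let $B$ be such a manifold, with holonomy $\ZZ/p$. Its dimension is at least three. Taking the component of translation along the subspace fixed by the holonomy gives a homomorphism from $\pi_1(B)$ onto a free abelian group. An element of the kernel with non-trivial holonomy would have a fixed point, since its linear part generates $\ZZ/p$. So the holonomy factors through a free abelian group, and hence through a surjection $\pi_1(B)\to\ZZ$. The kernel of this surjection consists of translations. Therefore $\pi_1(B)\cong\pi_1(B_\varphi)$ for some $\varphi$ of order $p$, and $B$ is diffeomorphic to $B_\varphi$ by Bieberbach's theorem. Apply \refthm{OddOrder}.
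\end{proof}

\end{document}
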